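\documentclass{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\hook}{\lrcorner\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Rm}{Rm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\begin{document}
\title{Half-flat nilmanifolds in complete and compact $\Gtwo$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct complete manifolds with holonomy $\Gtwo$ whose only end is asymptotic to the Hitchin evolution of a half-flat nilmanifold, modulo a free action of $\Z_2^2$. Their volume growth has exponent $4/3$, $3/2$ or $8/5$; in the last case the asymptotic model itself has holonomy $\Gtwo$. We also obtain metrics with holonomy $\Gtwo$ on a compact manifold that collapse to an interval along non-abelian nilpotent fibres.
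\end{abstract}

\vskip5pt\centerline{\small\textbf{MSC classification}: Primary 53C29; Secondary 53C25, 53C23, 22E25}\vskip15pt

An $\SU(3)$-structure $(\omega,\psi^+)$ on a $6$-manifold is half-flat if $\omega^2$ and $\psi^+$ are closed \cite{ChiossiSalamon}. Hitchin's evolution equations \cite{Hitchin} turn an invariant half-flat structure on a nilmanifold $N$ into a torsion-free $\Gtwo$-structure on the product of $N$ with an interval. Conti \cite{Conti} proved that exactly $24$ of the $34$ nilpotent Lie algebras of dimension six carry such a structure, and many of the resulting metrics are known explicitly \cite{GLPS,ChiossiSalamon,ApostolovSalamon}. By the splitting theorem, none of these metrics is complete unless it is flat. Some of them, however, are complete in one direction. One is led to ask whether they describe the end of a complete manifold with holonomy $\Gtwo$, or a region in a compact one.

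In dimension four, where $N$ is a Heisenberg nilmanifold, both things happen. The complete metrics are those of Tian and Yau \cite{TianYau} (see also \cite{Hein}), and Hein, Sun, Viaclovsky and Zhang \cite{HSVZ} found Ricci-flat metrics on the K3 surface that collapse to an interval along Heisenberg fibres. These results rest on K\"ahler geometry at an essential point, and their products with a torus have holonomy $\SU(2)$. For holonomy $\Gtwo$, complete metrics have been obtained with ends modelled on cones \cite{BryantSalamon}, on circle bundles over cones \cite{FHN} and on cylinders \cite{KovalevNordstrom}, and collapse with nilpotent structure has been studied formally in \cite{Li}. To our knowledge, no complete or compact example with holonomy $\Gtwo$ has been shown to realize a non-abelian half-flat nilmanifold in this way.

\smallskip
In this paper we answer both questions affirmatively. We prove the following (Theorems~\ref{thm:complete} and~\ref{thm:compact}).
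\begin{itemize}
\item For each of the three Lie algebras in Table~\ref{table:ends} there is a complete, simply connected manifold with holonomy $\Gtwo$ and one end, asymptotic to the evolution of a half-flat structure on that algebra.
\item There is a compact, simply connected $7$-manifold with a family of metrics of holonomy $\Gtwo$ that collapses to an interval. Away from the endpoints the curvature stays bounded, and the universal covers converge to the evolution of a half-flat structure on $(0,0,0,12,13,23)$.
\end{itemize}
In all cases the cross-section is the quotient of a nilmanifold by a free action of $\Z_2^2$. For $(0,0,0,12,13,23)$ the model metric has holonomy $\Gtwo$, so these examples do not reduce, even asymptotically, to Calabi--Yau or hyperk\"ahler geometry.

The construction superposes three Gibbons--Hawking spaces on a $T^3$-bundle over $\R\times T^3$, divides by a group $\Z_2^3$ of the kind used by Joyce \cite{Joyce}, and fills in the singularities with dihedral ALF spaces. In dimension four this use of ALF spaces goes back to Sen \cite{Sen} and was carried out by Foscolo \cite{Foscolo}; a non-compact version is in \cite{Salm}. Our ansatz is adapted from the toric $\Gtwo$-geometry of Madsen and Swann \cite{MadsenSwann}.

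Two difficulties are specific to our setting. First, the three Gibbons--Hawking spaces interact. We show that they can still be combined into an exactly closed $3$-form and an exactly closed $4$-form, which are dual to each other up to second order. Second, the remaining error is too large for Joyce's existence theorem: at the scale of the ALF spaces its $L^2$ norm is bounded, but not small. We prove a version of that theorem in which boundedness is enough, and which allows the manifold to be non-compact and collapsed.

\section{Half-flat nilmanifolds and torus bundles}
\label{sec:ansatz}
In this section we set up an ansatz that contains both the nilmanifold metrics and the Gibbons--Hawking metrics. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$, sums run over the three such permutations, and $dx_{jk}=dx_j\wedge dx_k$.

Let $B=\R\times(\R/2\pi\Z)^3$, with coordinates $t,x_1,x_2,x_3$. Consider a principal $T^3$-bundle over an open subset of $B$, with connection forms $\vartheta_i$ of period $2\pi$. Fix $\eps>0$ and put $\theta_i=\eps\vartheta_i$. Suppose that $h_i$ is a function of $t,x_j,x_k$ only, and that
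\begin{equation}
\label{eqn:monopole}
d\theta_i=-*_idh_i=-\left(\partial_th_i\,dx_{jk}+\partial_jh_i\,dx_k\wedge dt+\partial_kh_i\,dt\wedge dx_j\right).
\end{equation}
Given functions $A_i$, $G$, $H_i$ on the base, set
\begin{equation}
\label{eqn:ansatz}
\begin{aligned}
\varphi&=\sum A_i\,dt\wedge dx_i\wedge\theta_i+G\,dx_{123}-\sum dx_i\wedge\theta_{jk},\\
\Phi&=dt\wedge\theta_{123}-\sum h_i\,dx_{jk}\wedge\theta_{jk}-\sum H_i\,dt\wedge dx_{jk}\wedge\theta_i.
\end{aligned}
\end{equation}

\begin{lemma}
\label{lemma:closed}
If each $A_i-h_j-h_k$ depends only on $t$, and $\partial_tG=\sum A_i\partial_th_i$, then $\varphi$ is closed. If each $H_i-h_jh_k$ is independent of $x_i$, then $\Phi$ is closed.
\end{lemma}
\begin{proof}
In $d\varphi$ the coefficient of $\theta_i$ is $dA_i\wedge dt\wedge dx_i+dx_j\wedge d\theta_k-dx_k\wedge d\theta_j$. By \eqref{eqn:monopole}, this equals
\[\bigl(\partial_j(A_i-h_k)\,dx_j+\partial_k(A_i-h_j)\,dx_k\bigr)\wedge dt\wedge dx_i.\]
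The only other term is $(\partial_tG-\sum A_i\partial_th_i)\,dt\wedge dx_{123}$. In $d\Phi$ the coefficient of $\theta_{jk}$ is $-dt\wedge d\theta_i-dh_i\wedge dx_{jk}=0$, and that of $\theta_i$ is
\[-dH_i\wedge dt\wedge dx_{jk}-h_j\,dx_{ki}\wedge d\theta_k+h_k\,dx_{ij}\wedge d\theta_j=\partial_i(H_i-h_jh_k)\,dt\wedge dx_{123}.\]
There are no other terms, because the base has dimension four.
\end{proof}

Assume now that the $h_i$ are positive, and put $V=h_1h_2h_3$. The choice
\[A_i=h_jh_k,\qquad G=H_i=V\]
gives a pair $(\varphi_h,\Phi_h)$, which we call \emph{diagonal}. In the coframe
\begin{equation}
\label{eqn:coframe}
e^0=\sqrt V\,dt,\qquad e^i=\sqrt{h_jh_k}\,dx_i,\qquad e^{i+3}=\theta_i/\sqrt{h_i},
\end{equation}
define $\omega=\sum e^i\wedge e^{i+3}$ and $\psi^++i\psi^-=(e^1+ie^4)\wedge(e^2+ie^5)\wedge(e^3+ie^6)$. Then
\[\varphi_h=e^0\wedge\omega+\psi^+,\qquad \Phi_h=\tfrac12\omega^2-e^0\wedge\psi^-.\]
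So $\varphi_h$ is a $\Gtwo$-structure, \eqref{eqn:coframe} is orthonormal, and $\Phi_h=*\varphi_h$. The diagonal pair is not closed in general, but by Lemma~\ref{lemma:closed} it is closed in two cases.

In the first case $h_2=h_3=1$. Put $z=(t,x_2,x_3)$ and $(\eta_1,\eta_2,\eta_3)=(dx_1,-\theta_3,\theta_2)$. Then $\varpi_i=\theta_1\wedge dz_i+h_1dz_{jk}$ is the hyperk\"ahler triple of a Gibbons--Hawking metric, and
\begin{equation}
\label{eqn:product}
\varphi_h=-\eta_{123}+\sum\eta_i\wedge\varpi_i,\qquad \Phi_h=\tfrac12\varpi_1^2-\sum\eta_{jk}\wedge\varpi_i.
\end{equation}
The same formulae define a torsion-free $\Gtwo$-structure and its dual form on the product of any hyperk\"ahler $4$-manifold with a flat $3$-torus.

In the second case
\begin{equation}
\label{eqn:model}
h_i=1+\eps c_it,\qquad d\vartheta_i=-c_i\,dx_{jk},
\end{equation}
with constant $c_i$. The level sets of $t$ are copies of a nilmanifold $N$, with invariant coframe $dx_i,\vartheta_i$. On each of them $(\omega,\psi^+)$ is an invariant half-flat structure, and $\varphi_h$ is its Hitchin evolution; these are among the metrics of \cite{GLPS}. We call this pair the \emph{model}, and denote it by $(\bar\varphi,\bar\Phi)$.

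Suppose that $p$ of the $c_i$ are positive and the others are zero. Then the model is complete as $t\to\infty$. The arclength $s$ grows like $t^{1+p/2}$ and the volume like $t^{p+1}$. Hence the volume is of order $s^\gamma$, where
\[\gamma=\frac{2p+2}{p+2}.\]

\begin{table}
\caption{Lie algebras realized at infinity. The notation $(0,0,0,0,0,12)$ means $de^6=e^{12}$, and so on; the triple $\nu$ is used in Section~\ref{sec:caps}.}
\label{table:ends}
\[\begin{array}{|c|l|c|c|}
\hline
p&\text{Lie algebra of }N&\gamma&\nu\\
\hline
1&0,0,0,0,0,12&4/3&(1,2,2)\\
2&0,0,0,0,12,13&3/2&(1,1,2)\\
3&0,0,0,12,13,23&8/5&(1,1,1)\\
\hline
\end{array}\]
\end{table}

We shall use Bryant's criterion \cite{Bryant:Exceptional}: a torsion-free $\Gtwo$-structure on a simply connected manifold has holonomy $\Gtwo$ if and only if there is no non-zero parallel vector field.

When $c_1=c_2=c_3>0$, it shows that the model has holonomy $\Gtwo$. Indeed, $\mathrm O(3)$ acts isometrically on the universal cover, fixing a point. The tangent space there is the sum of three inequivalent irreducible modules, spanned by $e_0$, by the $e_i$ and by the $e_{i+3}$. For a suitable origin of $s$, the forms $e^i$ and $e^{i+3}$ scale like $s^{2/5}$ and $s^{-1/5}$. So the planes $e_0\wedge e_i$ and $e_0\wedge e_{i+3}$ have curvature $\pm6/(25s^2)$. The nullity of the curvature tensor is a submodule, hence zero.

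\section{Perturbation with bounded error}
\label{sec:perturbation}
In this section we prove the existence theorem that will be applied in Section~\ref{sec:metrics}. The equation we solve, and the argument showing that its solutions are torsion-free, are adapted from Joyce \cite[\S10.3]{Joyce}. The smallness of the error in $L^2$, required in \cite[\S11.6]{Joyce}, is replaced by condition (iii) below.

\begin{theorem}
\label{thm:perturbation}
Let $M_n$ be a sequence of connected $7$-manifolds. On each, let $\varphi$ be a closed $\Gtwo$-structure with complete metric, $\Phi$ a closed $4$-form, and $\rho\geq1$ a $1$-Lipschitz function. Put
\[\chi=\varphi-*\Phi,\qquad v(x)=\vol B\bigl(x,\rho(x)/4\bigr),\qquad \tau=\sup\bigl(|\chi|+\rho|\nabla\chi|\bigr).\]
Assume the following, with constants independent of $n$.
\begin{itemize}
\item[(i)] $|\nabla^l\Rm|\leq C_l\rho^{-2-l}$ and $|\nabla^l\varphi|\leq C_l\rho^{-l}$ for all $l\geq0$, and $v\geq\rho/C$.
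\item[(ii)] $\chi$ has compact support, $\|\chi\|_{L^2}\leq C$, and $\tau\to0$.
\item[(iii)] Every subsequence $(M_n,\varphi,x_n)$ with $\rho(x_n)$ bounded has a smooth pointed limit point that is a complete Riemannian product $\R\times Y$, with a translation-invariant $\Gtwo$-structure.
\end{itemize}
Then for large $n$ there is a smooth $3$-form $\xi$ on $M_n$ such that $\varphi+\xi$ is a torsion-free $\Gtwo$-structure, and $\sup|\xi|\to0$. Moreover, at every point $x$ such that $\chi$ vanishes on $B(x,\rho(x)/4)$,
\begin{equation}
\label{eqn:decay}
\rho^l|\nabla^l\xi|\leq C_l'\min\bigl\{v^{-1/2}+\tau,\;K_nv^{-1/2}\bigr\},
\end{equation}
where only $K_n$ depends on $n$.
\end{theorem}
\begin{proof}
We write $C$ for constants independent of $n$ and of the parameter $\delta$ below.

\emph{Step 1: the equation.} Let $\Theta(\varphi)=*_\varphi\varphi$. Decompose a $3$-form into $\Gtwo$-types as $\xi=\frac37f\varphi+*(\alpha\wedge\varphi)+\xi_{27}$, where $f$ is a function and $\alpha$ a $1$-form. The derivative of $\Theta$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$, see \cite[\S10.3]{Joyce}. So, for small $\xi$,
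\[\Theta(\varphi+\xi)=(1+f)*\varphi+2\alpha\wedge\varphi-*\xi-Q(\xi),\]
where $Q$ is smooth and vanishes to second order. Since $*\varphi=\Phi+*\chi$,
\begin{equation}
\label{eqn:Theta}
\Theta(\varphi+\xi)=(1+f)\Phi+2\alpha\wedge\varphi-*\bigl(\xi-(1+f)\chi+*Q(\xi)\bigr).
\end{equation}
Let $Q_\delta(\xi)$ be $Q(\xi)$ multiplied by a standard cut-off function of $|\xi|/\delta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $Q_\delta$ is defined for all $\xi$ and has Lipschitz constant at most $C\delta$. Put
\[\cN(\xi)=(1+f)\chi-*Q_\delta(\xi).\]
Let $E$ be the closure in $L^2$ of $\{db\mid b\in\Omega^2_c\}$, and $\Pi$ the orthogonal projection on $E$. We shall solve $\xi=\Pi\,\cN(\xi)$. This implies
\begin{equation}
\label{eqn:system}
d\xi=0,\qquad d^*\xi=d^*\cN(\xi).
\end{equation}
For small $\delta$ and large $n$, the map $\Pi\cN$ is a $\frac12$-contraction of $L^2$. Its iterates $\xi_m$, starting from $0$, converge to a solution $\xi$, and all have norm at most $2\|\chi\|_{L^2}$.

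\emph{Step 2: local estimates.} Choose $\kappa>0$ small, and let $\tilde B_x(a)\subset T_xM_n$ be the ball of radius $a\kappa\rho(x)$. By (i), $\exp_x$ is a local diffeomorphism on $\tilde B_x(10)$. After rescaling to unit size, the pulled-back metric and $\Gtwo$-structure satisfy uniform bounds of all orders. Let $\|\xi\|_x$ be the eighth root of the mean of $|\xi|^8+\rho(x)^8|\nabla\xi|^8$ on $\tilde B_x(1)$. It controls a scale-invariant H\"older norm.

Any two points of $B(x,2\kappa\rho(x))$ are joined by a path shorter than $4\kappa\rho(x)$. Lifting this path, we see that the second point has at least as many preimages in $\tilde B_x(6)$ as the first has in $\tilde B_x(2)$. By volume comparison, $\exp_x$ therefore has multiplicity at most $C\rho(x)^7/v(x)$ on $\tilde B_x(2)$. Volume comparison also shows that $v$ varies by a bounded factor on $B(x,2\kappa\rho(x))$.

If $\beta\in L^2\cap W^{1,8}_{\mathrm{loc}}$, then $d\Pi\beta=0$ and $d^*\Pi\beta=d^*\beta$. The interior estimate for $d+d^*$ on $\tilde B_x(2)$ gives
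\[\|\Pi\beta\|_x\leq C\sup_{y\in B(x,2\kappa\rho(x))}\|\beta\|_y+Cv(x)^{-1/2}\|\beta\|_{L^2}.\]
Let $w$ be either $v^{-1/2}+\tau$ or $v^{-1/2}$, and set $\|\beta\|_w=\sup_xw(x)^{-1}\|\beta\|_x$. By the chain rule, $\|\cN(\xi)\|_w\leq\|\chi\|_w+C(\delta+\tau)\|\xi\|_w$. Hence
\[\|\xi_{m+1}\|_w\leq C\bigl(\|\chi\|_w+\|\chi\|_{L^2}\bigr)+C(\delta+\tau)\|\xi_m\|_w.\]
Fix $\delta$ small. For large $n$, induction gives $\|\xi\|_w\leq2C(\|\chi\|_w+\|\chi\|_{L^2})$. The right-hand side is bounded independently of $n$ for the first weight, and finite for the second. Thus
\begin{equation}
\label{eqn:local}
\|\xi\|_x\leq C\min\bigl\{v(x)^{-1/2}+\tau,\;K_nv(x)^{-1/2}\bigr\}.
\end{equation}

\emph{Step 3: $\sup|\xi|\to0$.} Otherwise, along a subsequence, there are points $x_n$ at which $|\xi|$ is bounded below. By \eqref{eqn:local}, $v(x_n)$ is bounded, and by (i) so is $\rho(x_n)$. Pass to a limit $\R\times Y$ as in (iii). By \eqref{eqn:local}, a subsequence of the forms $\xi$ converges locally uniformly to a form $\xi_\infty\neq0$. It lies in $L^2$ by Fatou's lemma, and
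\[d\xi_\infty=0,\qquad d^*\bigl(\xi_\infty+*Q_\delta(\xi_\infty)\bigr)=0.\]
Let $T_a$ be the translation by $a$ along $\R$, with generator $Z$. Then
\[T_a^*\xi_\infty-\xi_\infty=d\int_0^aT_b^*(Z\hook\xi_\infty)\,db.\]
The primitive lies in $L^2$, so by completeness this form belongs to the space $E$ of $\R\times Y$. As $a\to\infty$, $T_a^*\xi_\infty$ tends weakly to zero. Therefore $\xi_\infty\in E$, and
\[\|\xi_\infty\|^2_{L^2}=-\langle\xi_\infty,*Q_\delta(\xi_\infty)\rangle\leq C\delta\|\xi_\infty\|_{L^2}^2.\]
This is a contradiction, since $\delta$ is small.

So $Q_\delta(\xi)=Q(\xi)$ for large $n$. The system \eqref{eqn:system} has injective symbol and H\"older coefficients. Schauder estimates on the balls $\tilde B_x(1)$ show that $\xi$ is smooth, and turn \eqref{eqn:local} into \eqref{eqn:decay}.

\emph{Step 4: the torsion vanishes.} We have $|d^*\xi|\leq C|\nabla\chi|+C(\delta+\tau)(|\xi|+|\nabla\xi|)$, and the curvature is bounded. The Weitzenb\"ock formula, applied to $\xi$ times cut-off functions, then gives $\nabla\xi\in L^2$. Hence $f$ and $\alpha$ lie in $W^{1,2}$. By \eqref{eqn:Theta} and \eqref{eqn:system},
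\[d\Theta(\varphi+\xi)=df\wedge\Phi+2\,d\alpha\wedge\varphi.\]
Since $\varphi+\xi$ is closed, the left-hand side has type $\Lambda^5_{14}$ with respect to $\varphi+\xi$ (see \cite{Bryant:Remarks}). Put
\[X=df\wedge*\varphi,\qquad X'=2\pi_7(d\alpha)\wedge\varphi,\qquad e=\|df\|^2_{L^2}+\|d\alpha\|^2_{L^2}.\]
Taking components in $\Lambda^5_7$ with respect to $\varphi$, we find
\[\|X+X'\|^2_{L^2}\leq C(\tau+\sup|\xi|)^2e.\]
The metric is complete, and $\varphi,\Phi$ are closed and bounded, so
\[\int df\wedge\Phi\wedge d\alpha=0,\qquad\int d\alpha\wedge d\alpha\wedge\varphi=0.\]
Since $X'=\pm4*\pi_7d\alpha$, the first identity gives $|\langle X,X'\rangle|\leq C\tau e$. The second says that $\|\pi_{14}d\alpha\|^2=2\|\pi_7d\alpha\|^2$, whence $e\leq C(\|X\|^2+\|X'\|^2)$. Altogether $e\leq C(\tau+\sup|\xi|)e$. For large $n$ this forces $e=0$, and so $d\Theta(\varphi+\xi)=0$.
\end{proof}

\section{Caps}
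\label{sec:caps}
In this section we close up one end of the model, at the price of a small amount of torsion.

For an even integer $m$, let $\cH_m\to\R^3\setminus\{0\}$ be the circle bundle with the radially invariant connection $\hat\vartheta$ of curvature $-*d(m/2r)$, where $r=|z|$. It is a power of the unit tangent bundle of $S^2$. So the map $z\mapsto-z$ lifts to an involution $\iota$ with $\iota^*\hat\vartheta=-\hat\vartheta$. Any two such lifts are conjugate by a rotation of the fibres. We need the following known fact.

\begin{proposition}[\cite{AtiyahHitchin,CherkisKapustin,ChenChen}; see {\cite[\S3]{Foscolo}}]
\label{prop:ALF}
Let $\nu\geq1$ and $m=2\nu-4$. There is a complete, simply connected hyperk\"ahler $4$-manifold $X_\nu$, called ALF of type $D_\nu$, in which the complement of a compact set is identified with $\{r>R\}\subset\cH_m/\iota$. On this end its hyperk\"ahler triple is
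\[\hat\vartheta\wedge dz_i+\Bigl(1+\frac m{2r}\Bigr)dz_{jk}+db_i,\qquad|\nabla^lb_i|=O(r^{-2-l}).\]
\end{proposition}
Only $\nu=1,2,3$ will be used. For $X_1$ one can take the double cover of the Atiyah--Hitchin manifold.

Let $\Gamma\cong\Z_2^3$ be generated by the involutions of $B$ given by
\[\sigma_i\colon(t,x_i,x_j,x_k)\mapsto(-t,\;x_i,\;-x_j,\;\pi-x_k).\]
The product $\sigma_i\sigma_j$ translates $x_k$ by $\pi$, and $\sigma_1\sigma_2\sigma_3$ translates each $x_i$ by $\pi$. So the $\sigma_i$ are the only non-trivial elements with fixed points. The fixed set of $\sigma_i$ is
\[\Lambda_i=\{t=0,\ \sin x_j=0,\ \cos x_k=0\}.\]
It consists of four circles, permuted simply transitively by $\Gamma/\langle\sigma_i\rangle$. The twelve circles in $\Lambda=\bigcup\Lambda_i$ are at distance at least $\pi/2$ from each other. From now on $r$ is the flat distance from $\Lambda$. The subgroup $\Gamma_0\cong\Z_2^2$ that preserves $t$ acts freely on $B$.

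Fix $\nu=(\nu_1,\nu_2,\nu_3)$ with $\nu_i\geq1$, and put
\[m_i=2\nu_i-4,\qquad c_i=-m_i/\pi.\]
Let $B_i=\R\times T^2$ be the space with coordinates $t,x_j,x_k$, in which $\Lambda_i$ projects to four points. Summing Green's functions, we obtain a unique harmonic function $u_i$ on the complement of these points, with a pole $m_i/2r$ at each, such that $u_i-c_i|t|$ tends to zero at infinity. It is $\Gamma$-invariant and even in $t$. By Fourier expansion, $u_i-c_i|t|$ and its derivatives are $O(e^{-|t|})$ for $|t|\geq1$.

\begin{lemma}
\label{lemma:bundle}
There is a circle bundle $P_i\to B\setminus\Lambda_i$, pulled back from $B_i$, with a connection $\vartheta_i$ and a lift of the action of $\Gamma$, such that
\[d\vartheta_i=-*_idu_i,\qquad\sigma_i^*\vartheta_i=-\vartheta_i,\qquad\sigma_j^*\vartheta_i=\sigma_k^*\vartheta_i=\vartheta_i.\]
Moreover $\sigma_j$ and $\sigma_k$ act trivially on the fibres over $\Lambda_j$ and $\Lambda_k$ respectively.
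\end{lemma}
\begin{proof}
Define $q\colon B_i\to\R^3$ by
\[q=(t\cos x_j\sin x_k,\ \sin x_j,\ -\cos x_k).\]
Then $q\circ\sigma_i=-q$ and $q\circ\sigma_j=q\circ\sigma_k=q$. The zeros of $q$ are the four poles, and its Jacobian there is $1$. Let $P_i=q^*\cH_{m_i}$, with $\sigma_i$ acting on $\cH_{m_i}$ by $\iota$, and $\sigma_j,\sigma_k$ acting on it trivially. This defines the action of $\Gamma$.

The closed form $-*_idu_i-q^*d\hat\vartheta$ has zero flux through a small sphere around each pole. Hence its fluxes through the tori $t=1$ and $t=-1$ are equal. They are also opposite, by invariance under $\sigma_j$. These cycles generate the second homology of the punctured $B_i$, so the form equals $da$ for some $a$. Averaging, we may assume that $a$ transforms under $\Gamma$ like $q^*\hat\vartheta$. Set $\vartheta_i=q^*\hat\vartheta+a$.
\end{proof}

Let $P\to B\setminus\Lambda$ be the fibre product of the $P_i$. The group $\Gamma$ acts freely on $P$. We describe $P/\Gamma$ near $\Lambda$ and at infinity.

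Consider the tube $r\leq\frac12$ around a component of $\Lambda_1$; the other cases follow by cyclic permutation. Its stabilizer is $\langle\sigma_1\rangle$. Let $z$ be the coordinates $(t,x_2,x_3)$ centred on the circle. The function $u_1-m_1/2r$ is smooth, even and harmonic. So $d\vartheta_1-d\hat\vartheta=da_1$ for a smooth form $a_1$ on the ball, with $\sigma_1^*a_1=-a_1$. The punctured ball is simply connected, so we can identify $P_1$ with $\cH_{m_1}$ in such a way that $\vartheta_1-a_1=\hat\vartheta$ and $\sigma_1=\iota$. Trivialize $P_2$ and $P_3$ along the circle, and then on the tube by radial parallel transport. By Lemma~\ref{lemma:bundle}, the fibre coordinates $y_2,y_3$ so obtained are $\sigma_1$-invariant. Thus
\begin{equation}
\label{eqn:tube}
\vartheta_1=\hat\vartheta+a_1,\qquad\vartheta_2=dy_2+a_2,\qquad\vartheta_3=dy_3+a_3,
\end{equation}
where the $a_i$ are smooth $1$-forms on the whole tube in $B$. Over the punctured tube, $P/\Gamma$ is an open subset of $(\cH_{m_1}/\iota)\times T^3$, where $T^3$ has coordinates $x_1,y_2,y_3$.

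Rescale the metric of $X_{\nu_1}$ by $\eps^2$, so that its end becomes $\{r>R\eps\}$. We replace the region $r\leq R\eps$ of the tube by the compact part of $X_{\nu_1}$ times $T^3$, which we call a \emph{core}. Doing the same for $\Lambda_2$ and $\Lambda_3$, we obtain a $7$-manifold $M(\nu)$, whose diffeomorphism type does not depend on $\eps$.

For $t\geq1$, the closed form $d\vartheta_i+c_idx_{jk}$ is $O(e^{-t})$. Integrating it from $t=\infty$, we obtain connections $\bar\vartheta_i=\vartheta_i+O(e^{-t})$ with $d\bar\vartheta_i=-c_idx_{jk}$, which transform under $\Gamma_0$ like the $\vartheta_i$. Parallel transport along $\partial_t$ identifies the only end of $M(\nu)$ with $[1,\infty)\times N/\Gamma_0$, where $N$ is the nilmanifold of \eqref{eqn:model}. The model $(\bar\varphi,\bar\Phi)$, formed with the $\bar\vartheta_i$, descends to this end.

\begin{lemma}
\label{lemma:pi1}
The manifold $M(\nu)$ is simply connected.
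\end{lemma}
\begin{proof}
By van Kampen's theorem, $\pi_1M(\nu)$ is the quotient of $\pi_1(P/\Gamma)$ by the normal closure of the fundamental groups of the ends of the $X_{\nu_i}$. In particular, the three circles of the torus fibre become trivial. So $\pi_1M(\nu)$ is a quotient of $\pi_1((B\setminus\Lambda)/\Gamma)$. As $\Lambda$ has codimension three, the latter is the group $\tilde\Gamma$ of all lifts of elements of $\Gamma$ to $\R^4$.

A non-trivial loop in the link $\R P^2$ of $\Lambda_i/\Gamma$ is killed as well. It represents a lift of $\sigma_i$ with fixed points, and all such lifts are conjugate. Products of two of them give the translations by $2\pi$ in $x_j$ and in $x_k$. Hence these lifts, for $i=1,2,3$, generate $\tilde\Gamma$.
\end{proof}

We can now construct the approximate solution. Here and below, $M(\nu)$ outside the cores is parametrized by $t\geq0$.

\begin{lemma}
\label{lemma:cap}
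For small $\eps$ there are a closed $3$-form $\varphi$ and a closed $4$-form $\Phi$ on $M(\nu)$ with the following properties.
\begin{itemize}
\item[(a)] On the cores and for $r\leq\eps^{2/3}$, they are the forms \eqref{eqn:product} of the rescaled $X_{\nu_i}$ times a flat torus with sides $2\pi$, $2\pi\eps$, $2\pi\eps$.
\item[(b)] For $t\geq2\eps^{-1/2}$ they equal $\bar\varphi$ and $\bar\Phi$.
\item[(c)] In between, they differ from a diagonal pair by
\[\begin{array}{ll}
O(\eps)&\text{for }\eps^{2/3}\leq r\leq2\eps^{2/3},\\
O(\eps^2/r)&\text{for }r\geq2\eps^{2/3},\ t\leq1,\\
O(\eps^2e^{-t/2})&\text{for }1\leq t\leq2\eps^{-1/2}.
\end{array}\]
Each covariant derivative costs a factor $O(1/r)$ in the first two regions and $O(1)$ in the third.
\end{itemize}
Consequently $\varphi$ is a $\Gtwo$-structure on $\{t\leq2\eps^{-1/2}\}$. The form $\chi=\varphi-*\Phi$ is supported in the regions of (c), obeys the same bounds there, and satisfies $\|\chi\|^2_{L^2}=O(\eps^7)$.
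\end{lemma}
\begin{proof}
Let $\bar u_i$ be a smooth even function of $t$ that vanishes for $|t|\leq\frac12$ and equals $c_i|t|$ for $|t|\geq1$. Put $h_i=1+\eps u_i$, $\bar h_i=1+\eps\bar u_i$, and
\[W=\bar u_1\bar u_2\bar u_3-\int_t^\infty\sum\bar u_j\bar u_k\,\partial_t(u_i-\bar u_i)\,dt.\]
The integrand is smooth on $B$ and odd in $t$. So $W$ is smooth and $\Gamma$-invariant, and $\partial_tW=\sum\bar u_j\bar u_k\partial_tu_i$. Define $(\varphi',\Phi')$ by \eqref{eqn:ansatz}, with
\begin{align*}
A_i&=1+\eps(u_j+u_k)+\eps^2\bar u_j\bar u_k,\\
G&=1+\eps\sum u_i+\eps^2\sum u_ju_k+\eps^3W,\\
H_i&=h_jh_k+\eps u_i\bar h_j\bar h_k.
\end{align*}
These forms are $\Gamma$-invariant, and closed by Lemma~\ref{lemma:closed}. Their coefficients differ from the diagonal ones by
\begin{gather*}
A_i-h_jh_k=\eps^2(\bar u_j\bar u_k-u_ju_k),\qquad G-V=\eps^3(W-u_1u_2u_3),\\
H_i-V=\eps u_i(\bar h_j\bar h_k-h_jh_k).
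\end{gather*}
In the regions of (c) the $h_i$ tend to $1$ uniformly, and near each point of $\Lambda$ at most one $u_i$ is singular. So $(\varphi',\Phi')$ satisfies the last two bounds in (c). We now modify this pair near $\Lambda$ and near infinity.

\emph{Near $\Lambda_1$.} Let $(\hat\varphi,\hat\Phi)$ be the closed diagonal pair with functions $(1+\eps m_1/2r,1,1)$ and connection $(\hat\vartheta,dy_2,dy_3)$. Let $\beta$ be either $\varphi'-\hat\varphi$ or $\Phi'-\hat\Phi$. Using \eqref{eqn:tube}, expand $\beta$ in the coframe
\[dz_1,\ dz_2,\ dz_3,\ dx_1,\ \eps\hat\vartheta,\ \eps\,dy_2,\ \eps\,dy_3.\]
Each term has a coefficient $\eps S$ or $\eps^2S/r$, where $S$ is a smooth function on the tube with uniformly bounded derivatives. Inspection of \eqref{eqn:ansatz} shows two things.
\begin{itemize}
\item Every term contains some $dz_i$. The only monomial of \eqref{eqn:ansatz} without a $dz_i$ is $dx_1\wedge\theta_{23}$, and its variation involves $dx_1\wedge a_2$ or $dx_1\wedge a_3$.
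\item The terms with a factor $1/r$ contain at least two of the $dz_i$, because $u_1$ appears only in front of such monomials.
\end{itemize}
Let $\mu_s$ be the dilation $z\mapsto sz$, lifted so as to preserve $\hat\vartheta$, and let $Z$ be the lift of $r\partial_r$. Then $\mu_s^*\beta=O(s)$ as $s\to0$. Since $\beta$ is closed,
\[\beta=dK,\qquad K=\int_0^1\mu_s^*(Z\hook\beta)\,\frac{ds}s.\]
The form $K$ is $\sigma_1$-invariant. Its coefficients are sums of terms $\eps z_iS$ and $\eps^2z_iS/r$, so $|\nabla^lK|=O(\eps r^{1-l})$ for $r\geq\eps^{2/3}$.

By Proposition~\ref{prop:ALF}, the triple of the rescaled $X_{\nu_1}$ differs from the triple $\varpi_i$ of $\hat\varphi$ by $db_i$, where now $|\nabla^lb_i|=O(\eps^3r^{-2-l})$. So its forms \eqref{eqn:product} differ from $\hat\varphi$ and $\hat\Phi$ by $dK'$, with $K'$ equal respectively to
\[-\sum\eta_i\wedge b_i\qquad\text{and}\qquad b_1\wedge\bigl(\varpi_1+\tfrac12db_1\bigr)-\sum\eta_{jk}\wedge b_i.\]
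For $r\geq\eps^{2/3}$ we again have $|\nabla^lK'|=O(\eps r^{1-l})$. Let $\zeta$ be a function of $r/\eps^{2/3}$ that goes from $0$ to $1$ on $[1,2]$. On $\eps^{2/3}\leq r\leq2\eps^{2/3}$, define $\varphi$ and $\Phi$ by adding $d(\zeta K+(1-\zeta)K')$ to $\hat\varphi$ and $\hat\Phi$. This interpolates between the forms in (a) and $(\varphi',\Phi')$, and gives the first bound in (c).

\emph{Near infinity.} Let $\beta$ be either $\varphi'-\bar\varphi$ or $\Phi'-\bar\Phi$. In the coframe $dt,dx_i,\eps\bar\vartheta_i$, its coefficients and their derivatives are $O(\eps e^{-3t/4})$ for $t\geq1$. Hence $\beta=dK$, where $K=-\int_t^\infty\partial_t\hook\beta$ obeys the same bound. Cut $K$ off between $t=\eps^{-1/2}$ and $t=2\eps^{-1/2}$. This gives (b), and preserves the third bound in (c).

Finally, $\chi$ vanishes for a diagonal pair and depends smoothly on $(\varphi,\Phi)$, so it obeys the bounds in (c). The torus fibres have volume $O(\eps^3)$, and $\Lambda$ has codimension three. Therefore
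\[\|\chi\|^2_{L^2}\leq C\eps^3\left(\eps^2(\eps^{2/3})^3+\int_0^1\frac{\eps^4}{r^2}\,r^2dr+\int_0^\infty\eps^4e^{-t}dt\right)=O(\eps^7).\qedhere\]
\end{proof}

\section{The metrics}
\label{sec:metrics}
In this section we prove the two main results. We keep the notation of Table~\ref{table:ends}.

\begin{theorem}
\label{thm:complete}
Let $p\in\{1,2,3\}$, and let $\nu$ be the corresponding triple. For all small $\eps>0$, the simply connected manifold $M(\nu)$ has a torsion-free $\Gtwo$-structure $\tilde\varphi$ whose metric is complete, with holonomy equal to $\Gtwo$. On the end $[1,\infty)\times N/\Gamma_0$, it is asymptotic to the evolution $\bar\varphi$ of an invariant half-flat structure on the nilmanifold $N$:
\[|\nabla^l(\tilde\varphi-\bar\varphi)|=O(s^{-\gamma/2-l}),\qquad l\geq0,\]
where $s$ is the distance from a fixed point. In particular, the curvature is $O(s^{-2})$, and balls of large radius $s$ have volume comparable to $s^\gamma$, with $\gamma=4/3$, $3/2$, $8/5$ respectively.
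\end{theorem}

\begin{theorem}
\label{thm:compact}
There is a compact, simply connected $7$-manifold $M$ with the following property. For every $\lambda>1$ it has a family of metrics $g_\eps$ with holonomy equal to $\Gtwo$ such that, as $\eps\to0$:
\begin{itemize}
\item $(M,g_\eps)$ converges in the Gromov--Hausdorff sense to the interval $[1,\lambda]$, with the metric $h^3dh^2$;
\item over each $[a,b]\subset(1,\lambda)$ lies a region $[a,b]\times N/\Gamma_0$, where $N$ has Lie algebra $(0,0,0,12,13,23)$. Its curvature stays bounded, and its universal cover converges smoothly to the metric of holonomy $\Gtwo$
\begin{equation}
\label{eqn:limit}
h^3dh^2+h^2\sum dx_i^2+h^{-1}\sum\theta_i^2,\qquad d\theta_i=-dx_{jk}.
\end{equation}
\end{itemize}
\end{theorem}

The approximate solutions for Theorem~\ref{thm:complete} are those of Lemma~\ref{lemma:cap}; there, $p$ of the $c_i$ equal $c=2/\pi$, and the others vanish. For Theorem~\ref{thm:compact} we join two caps.

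Take $M(1,1,1)$ with parameter $\eps$, and write $h=1+\eps ct$. Take $M(3,3,3)$ with parameter $\eps'=\lambda^{-3/2}\eps$, and mark its data with primes. Since $m_i'=-m_i$, we have $u_i'=-u_i$. We can choose $P'=P$ with the inverse torus action and the same action of $\Gamma$, and $\vartheta_i'=-\vartheta_i$. The two ends then have the same cross-section $N/\Gamma_0$, and $\bar\vartheta_i'=-\bar\vartheta_i$. Identify them by
\[t=T-\lambda^{-1/2}t',\qquad T=\frac{\lambda-1}{\eps c}.\]
Then $h=\lambda(1-\eps'ct')$, and substitution in \eqref{eqn:ansatz} shows that the model forms of the first cap are $\lambda^3$ and $\lambda^4$ times those of the second. Rescale the forms of the second cap accordingly, and glue the two caps along $T/3<t<2T/3$. For small $\eps$, both pairs coincide with the model there. We obtain a compact manifold $M$ with a closed $\Gtwo$-structure $\varphi$ and a closed $4$-form $\Phi$. It is simply connected by Lemma~\ref{lemma:pi1}.

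\begin{lemma}
\label{lemma:hypotheses}
On $M(\nu)$, for $\nu$ as in Table~\ref{table:ends}, and on $M$, for fixed $\lambda$, the pairs $(\eps^{-3}\varphi,\eps^{-4}\Phi)$ satisfy the hypotheses of Theorem~\ref{thm:perturbation} along any sequence $\eps\to0$. Here $\rho$ is one plus the distance from the cores, in the rescaled metric.
\end{lemma}
\begin{proof}
We estimate in the original metric, in which the relevant length is $\ell=\eps\rho$. Up to bounded factors, $\ell$ is $\eps$ on the cores, $r$ on the rest of $\{t\leq1\}$, and $t\sqrt V$ for $t\geq1$. In the compact case, $V$ is bounded above and below on the neck, and we use this description for $t\leq T/2$ and its primed version on the other half.

Near the cores, the bounds on $\Rm$ and $\varphi$ in (i) follow from Proposition~\ref{prop:ALF} and Lemma~\ref{lemma:cap}(a). Elsewhere, the coframe \eqref{eqn:coframe} has structure functions $O(\ell^{-1})$, and each derivative along the dual frame costs a further factor $O(\ell^{-1})$. Indeed, the structure functions are $O(\eps/r^2)$ for $t\leq1$. For $t\geq1$ they are constant multiples of
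\[\frac{\eps c_i}{h_i\sqrt V}=O\Bigl(\frac1{t\sqrt V}\Bigr),\]
up to terms that are $O(\eps e^{-t/2})$ with their derivatives and absent from the model. Together with Lemma~\ref{lemma:cap}(c), this gives the bounds on $\Rm$ and $\varphi$.

For $t\leq1$, a ball of radius $\ell/4$ has volume at least $\eps^3\ell^4/C$, so $v\geq\rho^4/C$. For $t\geq1$, the volume form is $\eps^3V\,dt\wedge dx_{123}\wedge\vartheta_{123}$, up to sign and a bounded factor. The ball contains a definite fraction of the cross-section over a $t$-interval of length comparable to $t$. Hence
\begin{equation}
\label{eqn:volume}
v\ \text{ is comparable to }\ \eps^{-4}tV,
\end{equation}
which is at least $\rho/C$. This proves (i).

Rescaling preserves the pointwise norm of $\chi$ and multiplies volumes by $\eps^{-7}$. So Lemma~\ref{lemma:cap} gives (ii), with $\tau=O(\eps)$. By Lemma~\ref{lemma:cap}(a), the pointed limits at bounded distance from a core are products $\R\times T^2\times X_{\nu_i}$, up to homothety. This proves (iii).
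\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
By Lemma~\ref{lemma:hypotheses} and Theorem~\ref{thm:perturbation}, for all small $\eps$ there is a torsion-free $\tilde\varphi=\varphi+\xi$ with $\xi$ uniformly small. Its metric is therefore complete. Fix $\eps$. Far out on the end, $\varphi=\bar\varphi$ and $\rho$ is comparable to $s$. By \eqref{eqn:volume}, $v$ is comparable to $s^\gamma$. The asymptotic estimate is then \eqref{eqn:decay}, and the statements on curvature and volume follow.

Suppose that the holonomy is not $\Gtwo$. By Lemma~\ref{lemma:pi1} and Bryant's criterion there is a parallel vector field. So $M(\nu)$ is a Riemannian product $\R\times Y$, with $Y$ complete and Ricci-flat. If $Y$ is compact, the volume growth is linear. If not, $Y$ has at least linear volume growth \cite{Yau}, and $M(\nu)$ has at least quadratic growth. Both cases contradict $1<\gamma<2$.
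\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
In the same way we obtain torsion-free structures $\varphi+\xi$ on $M$, with $\sup|\xi|\to0$. A compact, simply connected manifold has no non-zero parallel vector field, so the holonomy is $\Gtwo$. Let $g_\eps$ be $(\eps c)^2$ times the metric of $\varphi+\xi$.

On the neck, $(\eps c)^2$ times the metric of $\varphi$ is
\[h^3dh^2+h^2\sum(\eps c\,dx_i)^2+h^{-1}\sum(\eps^2c\,\bar\vartheta_i)^2.\]
Since $d(\eps^2c\,\bar\vartheta_i)=-(\eps c)^2dx_{jk}$, this is isometric to \eqref{eqn:limit} on the universal cover. In this metric the level sets of $h$ have diameter $O(\eps)$, and the two regions outside the neck have diameter $O(\eps^{1/2})$. As $\xi\to0$ uniformly, the Gromov--Hausdorff convergence follows.

Over $[a,b]$, the length corresponding to $\rho$ is bounded above and below in this metric, and $v\to\infty$ by \eqref{eqn:volume}. For small $\eps$, $\chi$ vanishes on the balls $B(x,\rho(x)/4)$ centred there. By \eqref{eqn:decay}, $\xi$ tends to zero with all its derivatives over $[a,b]$, which proves the second claim.
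\end{proof}

We end with a comment on the scope of these results. A non-abelian nilpotent Lie algebra can occur in a model of this kind only if it is one of the $23$ non-abelian half-flat algebras classified in \cite{Conti}. We have realized three of them, and do not know which of the others occur. The bound $\|\chi\|^2_{L^2}=O(\eps^7)$ is exactly what Theorem~\ref{thm:perturbation} requires, and it depends on the base $B$ having dimension four. For algebras such as that of the Iwasawa manifold, where the fibre is a $2$-torus, a more accurate approximate solution seems to be needed.

\end{document}
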